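\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[Steady bores on water flows with stagnation points]{Steady bores without dissipation on gravity water flows with stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct steady bores on an inviscid fluid of constant density over a flat bed. These are smooth traveling gravity waves whose profile rises strictly from one depth to another, with no loss of energy and no wave train at either end. Any two depths whose ratio is less than two can be prescribed. The limiting laminar flows contain a line of stagnation points. We also prove, for every bounded and possibly discontinuous vorticity function, that no bore exists without a counter-current on its shallow side.
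\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}

This paper is concerned with steady bores, that is, two-dimensional traveling gravity waves over a flat bed which connect two laminar flows of different depths. The fluid is inviscid and of constant density, and the pressure is constant on its free surface. We prove that such waves exist once the laminar flows are allowed to contain stagnation points.

The theory of rotational water waves has grown by admitting rougher vorticities and currents that overtake the wave. Large periodic waves without stagnation points were obtained in \cite{CS04} for regular and in \cite{CS11} for discontinuous vorticity. Periodic waves with stagnation points were constructed in \cite{W09} for small and in \cite{CSV,WW} for large amplitudes. Martin and Matioc \cite{MM}, whose work is our starting point, combined the two features. They found periodic waves bifurcating from two-layer laminar flows with a line of stagnation points, and the continuation of such branches is studied in \cite{FMW}. Solitary waves that may contain stagnation points or overhang appear in \cite{DPMW,HW}.

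Besides periodic and solitary waves, the classical theory knows a third kind of steady wave, the bore. Rayleigh \cite{Ra} showed that mass, momentum and energy cannot all be conserved in a transition between two different uniform streams, and bores on homogeneous water have since been attributed to dissipation, cf. \cite{BL}. Non-existence theorems of this type are a key step in the global theory of solitary waves, because a family of solitary waves might otherwise broaden into a pair of bores. They have been proved for monotone fronts without stagnation points \cite{CWW18,Wh} and for constant vorticity \cite{HW}. The bores that have been constructed need a different setting: two fluid layers under a rigid lid \cite{AT,CWW22}, a viscous fluid on an incline \cite{ST}, or a variable pressure applied to the surface \cite{CWZ}. To our knowledge it was not known whether the unforced water wave problem has a bore for any vorticity.

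We show that it does, and that the amplitude need not be small. Given depths $d_-<d_+<2d_-$, we find a smooth vorticity function and an exact smooth solution whose surface increases strictly from $d_-$ to $d_+$, cf. Theorem \ref{MT}. The front is long, and its shape can be prescribed up to an arbitrarily small error. Conversely, for any bounded vorticity function, the shallow end of a bore must carry a counter-current, and a bore with increasing profile cannot have all its streamlines monotone in the same direction, cf. Theorem \ref{T:nec}. Stagnation is therefore indispensable.

The counter-current is also the main obstacle. As in \cite{MM}, the laminar flows that we use support periodic waves, so a front should be expected to shed ripples. This phenomenon is familiar from \cite{Be,Lo}, and it is invisible to asymptotic expansions. We proceed in three steps. First we choose the vorticity so that there is a whole interval of laminar flows which are conjugate in the sense of Benjamin \cite{B71}, and we build an approximate bore that moves slowly through them. This amounts to solving Abel equations for the vorticity of the recirculating streamlines, an idea we take from the plasma waves of \cite{BGK} and the long eddies of \cite{VB}. Next we show that the linearized problem has three solvability conditions, two of which express the absence of ripples. Finally we meet these conditions by perturbing the vorticity function. Such perturbations were used in \cite{KL} to produce waves with many modes. Here the perturbation oscillates rapidly across the streamlines that turn back at the critical layer, with a phase tuned to that of the ripples. Its effect is then a power of the small parameter, and no exponentially small quantity has to be computed.

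The paper is organized as follows. Section \ref{Sec2} contains the equations, the necessary conditions, the approximate bores and the analytic setting. The linearized problem is solved in Section \ref{Sec3}, and the bores are constructed in Section \ref{Sec4}. Two technical proofs are given in the Appendix.

\section{The governing equations}\label{Sec2}

In a frame moving with the wave speed $c$, the water occupies the domain $\Omega:=\{(x,y):0<y<h(x)\}$. The velocity $(u,v)$ and the pressure $P$, measured from its atmospheric value, satisfy
\begin{equation}\label{Euler}
\left\{\begin{array}{ll}
(u-c)u_x+vu_y=-P_x&\text{in }\Omega,\\
(u-c)v_x+vv_y=-P_y-g&\text{in }\Omega,\\
u_x+v_y=0&\text{in }\Omega,\\
P=0,\quad v=(u-c)h'&\text{on }y=h(x),\\
v=0&\text{on }y=0,
\end{array}\right.
\end{equation}
where $g>0$. We introduce the stream function by $\nabla\psi=(-v,u-c)$ and consider flows with vorticity $u_y-v_x=-f(\psi)$. This leads to
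\begin{equation}\label{PB}
\left\{\begin{array}{ll}
\Delta\psi+f(\psi)=0&\text{in }\Omega,\\
\psi=m&\text{on }y=0,\\
\psi=0,\quad |\nabla\psi|^2+2gy=Q&\text{on }y=h(x).
\end{array}\right.
\end{equation}
Here $-m$ is the relative mass flux and $Q$ is the Bernoulli constant. The vorticity function $f$ is bounded and Borel measurable, so layers of constant vorticity are allowed. By a solution we mean $h\in C^1(\R)$ and $\psi\in C^1(\overline\Omega)\cap W^{2,2}_{loc}(\Omega)$ satisfying \eqref{PB}, the first equation holding almost everywhere. With $F(t):=\int_0^tf$, such a pair solves \eqref{Euler} for
\[
P=\tfrac12Q-gy-\tfrac12|\nabla\psi|^2-F(\psi).
\]

\medskip
\paragraph{\bf Laminar flow solutions}
A solution is laminar if $h\equiv d$ and $\psi$ depends only on $y$. It then satisfies
\begin{equation}\label{first}
\psi'^2+2F(\psi)=s(d)^2,\qquad s(d):=\sqrt{Q-2gd},
\end{equation}
and $P=g(d-y)$. We call a solution of \eqref{PB} a \emph{bore} if there are laminar solutions $(d_\pm,\psi_\pm)$ of the same problem with $d_-\ne d_+$ such that, as $x\to\pm\infty$,
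\[
h(x)\to d_\pm,\qquad (\psi,\psi_x,\psi_y)(x,zh(x))\to(\psi_\pm,0,\psi_\pm')(zd_\pm)
\]
uniformly for $z\in[0,1]$. After a reflection we may assume that $d_-<d_+$. We write $s_\pm:=s(d_\pm)$, so that $s_->s_+\ge0$.

\medskip
\paragraph{\bf Conditions for stagnation}
The field $(\psi_y^2+P,-\psi_x\psi_y)$ is divergence free and tangent to $\partial\Omega$. Hence the flow force $\int_0^h(\psi_y^2+P)\,dy$ does not depend on $x$, and every bore satisfies
\begin{equation}\label{force}
\int_0^{d_-}\psi_-'^2\,dy+\frac{g d_-^2}2=\int_0^{d_+}\psi_+'^2\,dy+\frac{g d_+^2}2.
\end{equation}

\begin{thm}[Stagnation is necessary]\label{T:nec}
Let $f$ be bounded and let $(h,\psi)$ be a bore with $d_-<d_+$.
\begin{itemize}
\item[$(i)$] The relative velocity $\psi_-'$ of the shallow flow takes both signs.
\item[$(ii)$] If $h'>0$, then the vertical velocity takes both signs in $\Omega$.
\end{itemize}
\end{thm}

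\begin{proof}
Suppose that $\psi_-$ is monotone, and let $I$ be the interval with endpoints $0$ and $m$. Both $\psi_\pm$ take all values in $I$. By \eqref{first} we have $|\psi_\pm'|=q_\pm(\psi_\pm)$ with $q_\pm:=(s_\pm^2-2F)^{1/2}$. The zeros of $q_\pm$ in $I$ are critical values of $\psi_\pm$ and form a null set. A change of variables gives
\[
\int_0^{d_-}\psi_-'^2\,dy=\int_Iq_-\,dt,\qquad \int_0^{d_+}\psi_+'^2\,dy\ge\int_Iq_+\,dt,\qquad d_\pm\ge\int_I\frac{dt}{q_\pm}.
\]
Since $q_-^2-q_+^2=2g(d_+-d_-)$, we infer from \eqref{force} that
\[
\frac g2(d_+^2-d_-^2)\le\int_I(q_--q_+)\,dt=2g(d_+-d_-)\int_I\frac{dt}{q_-+q_+}.
\]
In particular $I$ has positive length. But $4/(q_-+q_+)<1/q_-+1/q_+$, so the right-hand side is strictly less than $g(d_+^2-d_-^2)/2$. This proves $(i)$.

For $(ii)$ we may assume that $\psi_-'(d_-)<0$, replacing $\psi$ by $-\psi$ otherwise. Let $y_0$ be the largest zero of $\psi_-'$. Then $t_0:=\psi_-(y_0)>0$ and $2F(t_0)=s_-^2>s_+^2$. Thus $\psi_+$ omits the value $t_0$, and so $\psi_+<t_0$. Consequently $\psi_x<0$ somewhere on the line $y=y_0$. On the surface, however, $\psi_x=-h'\psi_y>0$ for $x$ near $-\infty$.
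\end{proof}

\medskip
\paragraph{\bf A family of conjugate flows}
From now on we fix
\begin{equation}\label{par}
0<d_-<d_+<2d_-,\qquad 2gd_+<Q<4gd_-,\qquad J:=[d_-,d_+].
\end{equation}
Then $0<s_+<s_-<\sqrt{Q/2}$. We choose $s_*\in(s_-,\sqrt{Q/2})$ and set
\[
\varrho_0(r):=\frac{1}{\pi g}\Big(\frac Q2-r^2\Big)>0,\qquad |r|\le s_*.
\]
A smooth function $\varrho>0$ on $[-s_*,s_*]$ is called \emph{admissible} if $\varrho=\varrho_0$ on $[-s_*,s_+/2]$. It determines a smooth vorticity function on the range of $Y$ by
\begin{equation}\label{frho}
Y(r):=\int_0^r\varrho,\qquad f(Y(r)):=\frac r{\varrho(r)},
\end{equation}
and $f(0)=0$. For small $|m|$ there is $r_m$ with $|r_m|<s_+/4$ and $Y(r_m)=m$. Given $s\in[s_+,s_-]$, put $\theta_m:=\arcsin(r_m/s)$. The formulas
\begin{equation}\label{param}
y=\int_{\theta_m}^\theta\varrho(s\sin t)\,dt,\qquad \psi=Y(s\sin\theta),\qquad\theta_m\le\theta\le\pi,
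\end{equation}
define a function $\psi(y)$ with $\psi'=s\cos\theta$ and $\psi''+f(\psi)=0$. It starts from the value $m$ and reaches the value $0$, with slope $-s$, at the height
\[
D(s):=\int_{\theta_m}^\pi\varrho(s\sin t)\,dt.
\]

We can prescribe $D$ by means of Schl\"omilch's form of the Abel inversion. Let $w\in C^\infty([0,s_*])$ vanish on $[0,s_+/2]$, and define
\[
\mathcal Aw(r):=\frac r\pi\int_0^{\pi/2}w'(r\sin t)\,dt\quad\text{for }r\ge0,\qquad \mathcal Aw(r):=0\quad\text{for }r<0.
\]
Then $\mathcal Aw$ is smooth and vanishes for $r\le s_+/2$, and $\int_0^\pi\mathcal Aw(s\sin t)\,dt=w(s)$. Indeed, this identity holds for the powers $s^l$, $l\ge1$, by Wallis' formula, and then in general by density. Therefore
\begin{equation}\label{Abel}
\text{adding $\mathcal Aw$ to $\varrho$ adds $w$ to $D$.}
\end{equation}
For $\varrho=\varrho_0$ we compute
\[
D(s)=\frac{Q-s^2}{2g}-w_m(s),\qquad w_m(s):=\int_0^{r_m}\frac{\varrho_0(r)\,dr}{\sqrt{s^2-r^2}}.
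\]
We multiply $w_m$ by a fixed cutoff that vanishes on $[0,s_+/2]$ and equals $1$ on $[s_+,s_*]$. The product is $O(m)$ in $C^1$. Hence there is $m_0>0$ such that $\varrho_*:=\varrho_0+\mathcal Aw_m$ is admissible for $|m|\le m_0$. We fix such an $m$. For $\varrho_*$ we have $D(s(a))=a$ for all $a\in J$.

Let $f_0$ be the vorticity function of $\varrho_*$, and let $\Psi(y,a)$, $0\le y\le a$, be given by \eqref{param} with $s=s(a)$. Then $\Psi(\cdot,a)$ \emph{is a laminar solution of depth $a$ for every $a\in J$, with the same $f_0$, $m$ and $Q$.} The velocity $\Psi_y$ has exactly one zero, at a nondegenerate maximum of $\Psi(\cdot,a)$. The maximal value $\kappa(a):=Y(s(a))$ satisfies $\kappa>\max\{m,0\}$ and $\kappa'<0$.

\begin{lem}\label{L:SL}
For $a\in J$, the Sturm--Liouville problem
\begin{equation}\label{SL}
-\varphi''-f_0'(\Psi)\varphi=\lambda\varphi,\qquad\varphi(0)=0,\qquad\varphi'(a)=\frac{g}{s(a)^2}\varphi(a),
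\end{equation}
has exactly one negative eigenvalue $-k(a)^2$. The second eigenvalue is $0$, with eigenfunction $\Psi_a$.
\end{lem}

\begin{proof}
We differentiate $\Psi(0,a)=m$, $\Psi(a,a)=0$ and $\Psi_y(a,a)=-s(a)$ with respect to $a$. As $\Psi_{yy}(a,a)=-f_0(0)=0$, this gives
\begin{equation}\label{Psia}
\Psi_a(0,a)=0,\qquad\Psi_a(a,a)=s(a),\qquad\Psi_{ay}(a,a)=g/s(a).
\end{equation}
So $\Psi_a$ solves \eqref{SL} with $\lambda=0$. It changes sign, because it equals $\kappa'(a)<0$ at the maximum point of $\Psi$. The function $\Psi_y$ solves the same differential equation and has only one zero in $[0,a]$. By Sturm's separation theorem, $\Psi_a$ has exactly one zero in $(0,a)$, and hence it is the second eigenfunction.
\end{proof}

The number $k(a)$ is the wave number of the ripples that have to be suppressed.

\medskip
\paragraph{\bf Approximate bores}
We prescribe the shape of the front as a nonconstant solution $a:\R\to(d_-,d_+)$ of
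\begin{equation}\label{shape}
\frac{da}{dX}=G(a),\quad\text{where }G\in C^\infty(J),\ \ G>0\text{ in }(d_-,d_+),\ \ G(d_\pm)=0,\ \ G'(d_\pm)=\mp1.
\end{equation}
An example is $a(X)=d_-+(d_+-d_-)/(1+e^{-X})$. In general $G(a(X))$ is comparable to $e^{-|X|}$. Throughout we write
\[
X:=\e x,\qquad\delta:=\e^2,\qquad a=a(X),\qquad z:=y/a,
\]
where $\e>0$ is small. A function is called \emph{slow} if it is a $C^\infty$ function of $(\delta,a,z)\in[0,\delta_0]\times J\times[0,1]$ for some $\delta_0>0$.

\begin{lem}\label{L:app}
Let $N\ge7$. There are vorticity functions $f_\delta\in C_c^\infty(\R)$, depending smoothly on $\delta$ and with $f_\delta(0)=0$, and a slow function $U$, with the following properties. For $\delta=0$ we have $U=\Psi(az,a)$, and $f_\delta=f_0$ near the range of $\Psi$. The pair
\[
h^0(x):=a(\e x),\qquad\psi^0(x,y):=U(\delta,a,y/a)
\]
satisfies $\psi^0=m$ on $y=0$ and $\psi^0=0$ on $y=h^0$. The residuals
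\[
R_1:=\Delta\psi^0+f_\delta(\psi^0),\qquad R_2:=\big(|\nabla\psi^0|^2+2gy-Q\big)\big|_{y=h^0}
\]
are $\delta^NG(a)$ times slow functions.
\end{lem}

\begin{proof}
See the Appendix.
\end{proof}

In particular, $\psi^0$ converges as $x\to\pm\infty$ to exact laminar solutions $\psi^0_\pm$ of depths $d_\pm$. We fix $N$ and always take $\e$ small. Constants $C$ may depend on $N$, but not on $\e$.

\medskip
\paragraph{\bf The analytic setting}
We need to vary the vorticity function without losing the exact laminar limits. Let $F_\delta(t):=\int_0^tf_\delta$ and
\[
\Pi(\psi):=|\nabla\psi|^2+2F_\delta(\psi)-s_-^2.
\]
By \eqref{first}, the slow function $\Pi^0:=\Pi(\psi^0)$ vanishes for $a=d_-$, and it equals $-2g(a-d_-)$ for $\delta=0$. The values in $(\kappa(d_+),\kappa(d_-))$ label the streamlines that come from the shallow side and turn back.

\begin{obs}\label{Obs}
Let $\tau\in C_c^\infty\big((\kappa(d_+),\kappa(d_-))\big)$. Assume that $\psi$ satisfies the boundary conditions in \eqref{PB} and
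\begin{equation}\label{ctrl}
\Delta\psi+f_\delta(\psi)+\tau(\psi)\Pi(\psi)=0.
\end{equation}
Let $T$ be the diffeomorphism of $\R$ with $T''=\tau T'$ and $T(t)=t$ for $t\le\kappa(d_+)$. Since $\Delta T(\psi)=T'(\psi)\Delta\psi+T''(\psi)|\nabla\psi|^2$, the function $T(\psi)$ solves \eqref{PB} for the vorticity function $f\in C_c^\infty(\R)$ defined by
\begin{equation}\label{newf}
f\circ T=T'f_\delta+T''(2F_\delta-s_-^2).
\end{equation}
\end{obs}

We use three choices of $\tau$. Fix $0\le\eta\in C_c^\infty\big((\kappa(d_+),\kappa(d_-))\big)$ whose support is a nondegenerate interval. Let
\[
\Theta(x):=\int_0^xk(a(\e t))\,dt
\]
be the phase of the ripples. As functions of $X$, the quantity $\e\Theta$ has positive derivative and does not depend on $\e$, while $\kappa(a)$ has negative derivative. So there is $\sigma\in C^\infty(\R)$, independent of $\e$, such that $\sigma'<0$ and
\begin{equation}\label{sigma}
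\sigma(\kappa(a))=\e\Theta\qquad\text{whenever }\kappa(a)\in\operatorname{supp}\eta.
\end{equation}
We define real functions $\tau_0,\tau_1,\tau_2$ by
\begin{equation}\label{taus}
\tau_0:=\e^{3/2}\eta',\qquad\tau_1+i\tau_2:=\e^{1/2}\eta\,e^{i\sigma/\e},
\end{equation}
and set $\tau_\mu:=\sum_j\mu_j\tau_j$ for $\mu\in\R^3$. Note that $\|\tau_j\|_{C^l}\le C\e^{1/2-l}$. Moreover, $\eta(\psi^0)$ vanishes for $a$ near $d_+$ and $\Pi^0$ vanishes for $a=d_-$. Therefore
\begin{equation}\label{decay}
\eta(\psi^0)\Pi^0\text{ and }\eta'(\psi^0)\Pi^0\text{ are $G(a)$ times slow functions.}
\end{equation}

Let $\Omega^0:=\{0<y<h^0(x)\}$ and $\varpi(x):=(\cosh\e x)^{9/10}$. We work in the spaces
\begin{align*}
\mathbb X&:=\{\phi:\ \varpi\phi\in H^4(\Omega^0),\ \phi|_{y=0}=0\},\\
\mathbb Y&:=\{(g_1,g_2):\ \varpi g_1\in H^2(\Omega^0),\ \varpi g_2\in H^{5/2}(\R)\},
\end{align*}
with the corresponding weighted norms. Choose a cutoff $\vartheta(z)$ which equals $1$ near $z=1$ and is supported where $\psi^0_y\le-1/C$. To a small $\phi\in\mathbb X$ we associate
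\begin{equation}\label{change}
\begin{gathered}
\zeta:=-\frac{\vartheta\phi}{\psi^0_y},\qquad\Phi(x,y):=(x,y+\zeta(x,y)),\\
h:=h^0+\zeta|_{y=h^0},\qquad\psi:=\big(\psi^0+(1-\vartheta)\phi\big)\circ\Phi^{-1}.
\end{gathered}
\end{equation}
Then $\Phi$ maps $\Omega^0$ onto $\Omega$, and $\psi$ has the correct values on the bed and on the surface. It remains to find a zero of $\mathcal N=(\mathcal N_1,\mathcal N_2)$, where
\begin{align*}
\mathcal N_1(\phi,\mu)&:=\big(\Delta\psi+f_\delta(\psi)+\tau_\mu(\psi)\Pi(\psi)\big)\circ\Phi,\\
\mathcal N_2(\phi,\mu)&:=\frac1{2\psi^0_y}\big(|\nabla\psi|^2+2gy-Q\big)\circ\Phi\,\Big|_{y=h^0}.
\end{align*}
To describe its derivative we set
\[
L_1\phi:=\Delta\phi+f_\delta'(\psi^0)\phi,\qquad L_2\phi:=\big(\phi_y-h^0_x\phi_x-\rho\phi\big)\big|_{y=h^0},\qquad\rho:=\frac{\nabla\psi^0\cdot\nabla\psi^0_y+g}{(\psi^0_y)^2}\Big|_{y=h^0},
\]
and
\[
\mathcal L(\phi,\mu):=\big(L_1\phi+\tau_\mu(\psi^0)\Pi^0,\ L_2\phi\big).
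\]

\begin{lem}\label{L:N}
The map $\mathcal N$ is of class $C^2$, with values in $\mathbb Y$, on a ball about $0$ in $\mathbb X\times\R^3$ whose radius does not depend on $\e$. On this ball
\[
\|\mathcal N(0)\|\le C\e^{2N-1/2},\qquad\|D\mathcal N(0)-\mathcal L\|\le C\e^{2N},\qquad\|D^2\mathcal N\|\le C\e^{-4}.
\]
\end{lem}

\begin{proof}
The first bound follows from Lemma \ref{L:app}, since $\|\varpi G\|_{L^2(\R)}\le C\e^{-1/2}$. The first variation of $\psi$ at a fixed point of the fluid is $(1-\vartheta)\phi-\zeta\psi^0_y=\phi$, and $\nabla\psi^0=\psi^0_y(-h^0_x,1)$ on $y=h^0$. Hence
\[
D\mathcal N(0)(\phi,\mu)=\mathcal L(\phi,\mu)+(\zeta\,\partial_yR_1,0),
\]
which gives the second bound.

The pull-back by $\Phi$ replaces $\partial_y$ by $(1+\zeta_y)^{-1}\partial_y$ and $\partial_x$ by $\partial_x-\zeta_x(1+\zeta_y)^{-1}\partial_y$. The spaces $H^2(\Omega^0)$ and $H^{5/2}(\R)$ are algebras, uniformly in $\e$, and $\varpi\ge1$. So all terms without $\tau_\mu$ are smooth, with bounds independent of $\e$. In the remaining term we write $\Pi(\psi)\circ\Phi$ as $\Pi^0$ plus a smooth function of $\phi$ that vanishes at $0$. For small $\phi$, the factor $\tau_\mu(\psi)\circ\Phi$ vanishes when $X\ge C$, and $\Pi^0$ decays like $e^{X}$ as $X\to-\infty$. The second derivative of this term is therefore bounded by $C\e^{-1/2}\max_j\|\tau_j\|_{C^4}\le C\e^{-4}$.
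\end{proof}

\section{Analysis of the linearized problem}\label{Sec3}

Our aim is a right inverse of $\mathcal L$ whose norm grows only like a power of $1/\e$. For $\phi$ and $\chi$ vanishing on the bed we set
\begin{gather*}
B(\phi,\chi):=\int_{\Omega^0}\big(\nabla\phi\cdot\nabla\chi-f_\delta'(\psi^0)\phi\chi\big)\,dx\,dy-\int_\R\rho\,(\phi\chi)|_{y=h^0}\,dx,\\
\ell_j(\chi):=\int_{\Omega^0}\tau_j(\psi^0)\Pi^0\chi\,dx\,dy.
\end{gather*}
The weak form of $\mathcal L(\phi,\mu)=(g_1,g_2)$ is
\begin{equation}\label{weak}
B(\phi,\chi)-\sum_{j=0}^2\mu_j\ell_j(\chi)=-\int_{\Omega^0}g_1\chi\,dx\,dy+\int_\R g_2\,\chi|_{y=h^0}\,dx.
\end{equation}

\subsection{Separation of the modes}
We write $\phi(x,y)=a^{-1/2}\hat\phi(x,z)$. Let $\langle\cdot,\cdot\rangle$ and $|\cdot|_0$ denote the inner product and norm of $L^2(0,1)$, and $|\cdot|_1$ the norm of $H^1(0,1)$. With $K:=-a^{-1}G(a)(z\partial_z+1/2)$ we have
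\begin{equation}\label{Bhat}
B(\phi,\chi)=\int_\R\Big[\langle\hat\phi_x+\e K\hat\phi,\hat\chi_x+\e K\hat\chi\rangle+\mathfrak a(\hat\phi,\hat\chi)+\e^2\mathfrak b(\hat\phi,\hat\chi)\Big]dx.
\end{equation}
Here $\mathfrak a$ is the quadratic form of \eqref{SL}, transplanted to $(0,1)$. The form $\mathfrak b$ is symmetric and bounded on $H^1(0,1)$, with slow coefficients. This is because $f_\delta'(\psi^0)-f_0'(\Psi)$ and $\rho-g/s(a)^2$ are $\delta$ times slow functions.

Let $e_0(a,z)$ and $e_1(a,z)$ be normalized eigenfunctions of $\mathfrak a$ for the eigenvalues $\lambda_0=0$ and $\lambda_1=-k(a)^2$. They are smooth in $(a,z)$. We choose the signs so that $e_1>0$ for $z>0$ and
\[
G(a)\,a^{1/2}\Psi_a(az,a)=p\,e_0\qquad\text{with }p=p(X)>0.
\]
Thus $p$ is $G(a)$ times a smooth positive function of $a$. It follows that $W:=p_{XX}/p$ is a smooth function of $a\in J$, and $W=G'(d_\pm)^2=1$ at $a=d_\pm$.

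We decompose
\[
\hat\phi=c_0(x)e_0+c_1(x)e_1+\phi_\perp,\qquad\hat\chi=b_0(x)e_0+b_1(x)e_1+\chi_\perp,
\]
where $\phi_\perp$ and $\chi_\perp$ are orthogonal to $e_0$ and $e_1$ for each $x$. For a function $w$ of $x$ let $\|w\|_\pm:=\|\varpi^{\pm1}w\|_{L^2(\R)}$. Let $\mathbb V_\pm$ be the space of all $\phi$ with $\varpi^{\pm1}\phi\in H^1(\Omega^0)$ and $\phi|_{y=0}=0$, normed by
\[
\nn\phi_\pm:=\|c_0'\|_\pm+\e\|c_0\|_\pm+\e^{1/2}\big(\|c_1'\|_\pm+\|c_1\|_\pm\big)+\big\||\partial_x\phi_\perp|_0\big\|_\pm+\big\||\phi_\perp|_1\big\|_\pm.
\]
Then
\begin{equation}\label{equiv}
\|\varpi^{\pm1}\phi\|_{H^1(\Omega^0)}\le C\e^{-1}\nn\phi_\pm.
\end{equation}
The real and imaginary parts $y_1,y_2$ of $k^{-1/2}e^{i\Theta}$ have Wronskian $1$ and solve
\[
y''+\tilde k^2y=0,\qquad\tilde k^2:=k^2-k^{1/2}(k^{-1/2})_{xx}=k^2+O(\e^2).
\]
We compare $B$ with the diagonal form
\[
B^0(\phi,\chi):=\int_\R\big(c_0'b_0'+\e^2Wc_0b_0\big)dx+\int_\R\big(c_1'b_1'-\tilde k^2c_1b_1\big)dx+B(\phi_\perp,\chi_\perp).
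\]
Here and below $B$ and $\ell_j$ are also applied to functions of $(x,z)$, through the correspondence $\phi\leftrightarrow\hat\phi$.

\begin{lem}\label{L:diag}
We have $|B(\phi,\chi)-B^0(\phi,\chi)|\le C\e^{1/2}\nn\phi_+\nn\chi_-$. Moreover, $\mathfrak b(e_0,e_0)=1$ for $\delta=0$ and $a=d_\pm$.
\end{lem}

\begin{proof}
Put $n_j:=G\partial_ae_j+Ke_j$, so that $(\partial_x+\e K)(c_je_j)=c_j'e_j+\e c_jn_j$. An integration by parts gives
\begin{gather*}
B(c_je_j,b_je_j)=\int_\R\big(c_j'b_j'+(\lambda_j+\e^2W_j)c_jb_j\big)dx,\\
W_j:=|n_j|_0^2+\mathfrak b(e_j,e_j)-G\partial_a\langle n_j,e_j\rangle.
\end{gather*}
We claim that $W_0=W$ for $\delta=0$. Differentiating the residuals yields
\[
L_1\psi^0_x=\partial_xR_1,\qquad 2\psi^0_yL_2\psi^0_x=\partial_xR_2.
\]
The function $\psi^0_x/\e$ vanishes on the bed and corresponds to $pe_0+\delta w$, with $w$ slow. Let $b\in C_c^\infty(\R)$ be a function of $X$. Then $B(pe_0+\delta w,be_0)=O(\e^{2N-1})$. Since $\mathfrak a(w,e_0)=0$, we also have $B(\delta w,be_0)=O(\e^3)$. Hence
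\[
\e\int_\R(p_Xb_X+W_0pb)\,dX=B(pe_0,be_0)=O(\e^3),
\]
and the claim follows as $\e\to0$. At $a=d_\pm$ we have $G=0$ and $n_0=0$, which proves the last assertion of the lemma. We also see that the diagonal terms of $B$ and $B^0$ differ by at most
\[
C\int_\R\big(\e^4|c_0b_0|+\e^2|c_1b_1|\big)dx\le C\e\nn\phi_+\nn\chi_-.
\]

Now let $w(x,\cdot)$ vanish at $z=0$ and be orthogonal to $e_j$ for all $x$. Then $\mathfrak a(e_j,w)=0$ and $\langle e_j,w_x\rangle=-\e\langle G\partial_ae_j,w\rangle$. We insert this in \eqref{Bhat} and integrate the term $\e c_j\langle n_j,w_x\rangle$ by parts. The result is
\[
|B(c_je_j,w)|\le C\e\int_\R\big(|c_j'|+\e|c_j|\big)|w|_1\,dx.
\]
We apply this with $j=0$, $w=b_1e_1+\chi_\perp$, and with $j=1$, $w=\chi_\perp$. In both cases the right-hand side is at most $C\e^{1/2}\nn\phi_+\nn\chi_-$. The remaining terms are estimated in the same way, because $B$ is symmetric.
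\end{proof}

\subsection{The solvability conditions}
The three functions given by
\[
\hat\chi^0:=\e^{-1/2}pe_0,\qquad\hat\chi^1:=y_1e_1,\qquad\hat\chi^2:=y_2e_1
\]
are bounded in $\mathbb V_-$, uniformly in $\e$.

\begin{lem}\label{L:model}
If $\ell\in\mathbb V_-^*$ vanishes on $\chi^0,\chi^1,\chi^2$, then there is $\phi\in\mathbb V_+$, depending linearly on $\ell$, such that $B^0(\phi,\cdot)=\ell$ and $\nn\phi_+\le C\|\ell\|$.
\end{lem}

\begin{proof}
The problem splits into three parts.

By Lemma \ref{L:SL}, the form $\mathfrak a$ is uniformly coercive on the orthogonal complement of $e_0$ and $e_1$. Conjugation by $\varpi$ changes \eqref{Bhat} by $O(\e)$, since $|\varpi'|\le\e\varpi$. The Lax--Milgram theorem therefore provides $\phi_\perp$.

In the variable $X$, the equation for $c_0$ involves the operator $-\partial_X^2+W$. It acts from $H^1$ to $H^{-1}$, both with the weight $(\cosh X)^{9/10}$. As $9/10<1$, the operator $-\partial_X^2+1$ is an isomorphism between these spaces, and $W-1$ is a compact perturbation. The solutions of the homogeneous equation are the multiples of $p$ and functions that grow like $e^{|X|}$ at one end at least. So the range is the annihilator of $p$, and there is a bounded right inverse on it. In passing from $x$ to $X$, the form acquires a factor $\e$ and each of the two norms a factor $\e^{1/2}$. The bound for $c_0$ is thus uniform.

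Finally, $\ell(b_1e_1)=\int_\R(\gamma_0b_1+\gamma_1b_1')\,dx$ with $\|\gamma_0\|_++\|\gamma_1\|_+\le C\e^{1/2}\|\ell\|$. We define $c_1$ and $q$ by
\[
y_jq-y_j'c_1=\int_x^\infty(\gamma_0y_j+\gamma_1y_j')\,dt,\qquad j=1,2.
\]
Then $c_1'=q+\gamma_1$ and $q'=-\tilde k^2c_1-\gamma_0$, which is the equation to be solved. By assumption, the integrals over $\R$ vanish, so we may also integrate from $-\infty$. Hence
\[
|c_1(x)|+|q(x)|\le C\int_{|t|\ge|x|}(|\gamma_0|+|\gamma_1|)\,dt.
\]
For $|t|\ge|x|$ we have $\varpi(x)\le Ce^{-0.9\e(|t|-|x|)}\varpi(t)$. Young's inequality gives $\|c_1\|_++\|c_1'\|_+\le C\e^{-1/2}\|\ell\|$, as required.
\end{proof}

The next lemma shows that the perturbations \eqref{taus} remove the three obstructions.

\begin{lem}\label{L:ctrl}
The functionals $\ell_0,\ell_1,\ell_2$ are bounded in $\mathbb V_-^*$, uniformly in $\e$. The matrix $(\ell_j(\chi^l))_{0\le j,l\le2}$ converges as $\e\to0$ to an invertible matrix.
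\end{lem}

\begin{proof}
We use repeatedly that $\|G\|_+\le C\e^{-1/2}$. By \eqref{decay},
\[
|\ell_0(\chi)|\le C\e^{3/2}\int_\R G\,|\hat\chi|_0\,dx\le C\e\big\||\hat\chi|_0\big\|_-\le C\nn\chi_-.
\]
The same estimate shows that $\ell_0(\chi^1)$ and $\ell_0(\chi^2)$ are $O(\e^{1/2})$. Since $\chi^0=\e^{-1/2}G\Psi_a$ and $da=\e G\,dx$, we find
\begin{align*}
\lim_{\e\to0}\ell_0(\chi^0)&=-2g\int_J(a-d_-)\frac d{da}\Big(\int_0^a\eta(\Psi)\,dy\Big)da\\
&=2g\int_J\int_0^a\eta(\Psi)\,dy\,da>0.
\end{align*}
There are no boundary terms because $\eta(\Psi)$ vanishes for $y=a$ and for $a=d_+$.

Now let $\ell:=\ell_1+i\ell_2$ and $S(a,z):=\sigma(\Psi(az,a))$. We have $\sigma(U)/\e=S/\e+\e S_1$ with $S_1$ slow. By \eqref{decay},
\[
\ell(\chi)=\e^{1/2}\int_\R G\,I(\hat\chi)\,dx,\qquad I(w):=\int_0^1\alpha_\e e^{iS/\e}w\,dz.
\]
The amplitude $\alpha_\e(a,z)$ is supported away from $z=0$ and $z=1$. It equals $\alpha_0+O(\e)$ in every $C^l$, where
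\[
G\alpha_0=-2g\,a^{1/2}(a-d_-)\,\eta(\Psi(az,a)).
\]
For each $a\in J$, the phase $S(a,\cdot)$ has exactly one critical point $z_c(a)$, and $S_{zz}>0$ there. Van der Corput's lemma \cite[Chapter VIII]{St} gives $|I(w)|\le C\e^{1/2}|w|_1$. Therefore
\[
|\ell(b_1e_1+\chi_\perp)|\le C\e^{1/2}\big\||b_1e_1+\chi_\perp|_1\big\|_-\le C\nn\chi_-.
\]
The stationary phase formula \cite[Theorem 7.7.5]{Ho} and \eqref{sigma} yield, for $j=0,1$,
\begin{equation}\label{SP}
\ell(b_je_j)=\e\,e^{i\pi/4}\int_\R M_j(X)e^{i\Theta}b_j\,dx+O\Big(\e^2\int_\R G|b_j|\,dx\Big),
\end{equation}
where
\[
M_j:=\sqrt{2\pi}\,G\alpha_0e_jS_{zz}^{-1/2}\big|_{z=z_c}.
\]
The functions $M_j$ are smooth and compactly supported in $X$, and they do not depend on $\e$. Moreover $M_1\le0$ and $M_1\not\equiv0$.

For $j=0$ we integrate by parts in \eqref{SP}, using $\Theta'=k\ge1/C$, and obtain
\[
|\ell(b_0e_0)|\le C\e\int_\R G\big(|b_0'|+\e|b_0|\big)dx\le C\e^{1/2}\nn\chi_-.
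\]
Thus $\ell$ is uniformly bounded, and $\ell(\chi^0)\to0$. For $j=1$ we take $b_1=k^{-1/2}e^{\pm i\Theta}$ in \eqref{SP}. As $\e\to0$,
\[
\ell(\chi^1)+i\ell(\chi^2)\to0,\qquad\ell(\chi^1)-i\ell(\chi^2)\to2\Lambda:=e^{i\pi/4}\int_\R M_1k^{-1/2}\,dX\ne0.
\]
So $\ell(\chi^1)\to\Lambda$ and $\ell(\chi^2)\to i\Lambda$. The limiting matrix is block diagonal, and its lower block has determinant $|\Lambda|^2$.
\end{proof}

\begin{lem}\label{L:inv}
The operator $\mathcal L$ has a right inverse $\mathcal R:\mathbb Y\to\mathbb X\times\R^3$ with $\|\mathcal R\|\le C\e^{-3}$.
\end{lem}

\begin{proof}
Given $\ell\in\mathbb V_-^*$, Lemma \ref{L:ctrl} provides a unique $\mu$ such that $\ell+\sum_j\mu_j\ell_j$ vanishes on $\chi^0,\chi^1,\chi^2$, and $|\mu|\le C\|\ell\|$. By Lemma \ref{L:model}, the map
\[
\mathbb V_+\times\R^3\ni(\phi,\mu)\mapsto B^0(\phi,\cdot)-\sum_j\mu_j\ell_j\in\mathbb V_-^*
\]
has a uniformly bounded right inverse. By Lemma \ref{L:diag} and a Neumann series, the same holds with $B$ in place of $B^0$.

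In view of \eqref{equiv}, the right-hand side of \eqref{weak} has norm at most $C\e^{-1}\|(g_1,g_2)\|_{\mathbb Y}$ in $\mathbb V_-^*$. We obtain a weak solution with
\[
|\mu|\le C\e^{-1}\|(g_1,g_2)\|_{\mathbb Y},\qquad\|\varpi\phi\|_{H^1}\le C\e^{-2}\|(g_1,g_2)\|_{\mathbb Y}.
\]
Furthermore $\|\varpi\tau_j(\psi^0)\Pi^0\|_{H^2}\le C\e^{-2}$ by \eqref{decay}. The domain and the coefficients of $(L_1,L_2)$ are smooth, uniformly in $\e$. We apply the elliptic estimates of \cite{ADN} on cells of unit length and sum them with the weight $\varpi$. This gives $\|\phi\|_{\mathbb X}\le C\e^{-3}\|(g_1,g_2)\|_{\mathbb Y}$.
\end{proof}

\section{Existence of water flows forming a bore}\label{Sec4}

We can now solve the nonlinear problem.

\begin{lem}\label{L:sol}
For all small $\e$, the problem \eqref{PB} has a smooth bore $(h,\psi)$ with limiting depths $d_\pm$, for some $f\in C_c^\infty(\R)$. It satisfies
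\begin{equation}\label{close}
\|\varpi(h-h^0)\|_{C^2(\R)}\le C\e^{2N-4}.
\end{equation}
Its stream function is obtained from a zero $(\phi,\mu)$ of $\mathcal N$ by \eqref{change} and Observation \ref{Obs}, where
\begin{equation}\label{small}
\|\phi\|_{\mathbb X}+|\mu|\le C\e^{2N-4},\qquad\|f-f_\delta\|_{C^3}+\|T'-1\|_{C^4}\le C\e^{2N-7}.
\end{equation}
\end{lem}

\begin{proof}
Consider the map $w\mapsto w-\mathcal N(\mathcal Rw)$ on the ball $\|w\|_{\mathbb Y}\le\e^{2N-1}$. Its derivative is $(\mathcal L-D\mathcal N(\mathcal Rw))\mathcal R$. By Lemmas \ref{L:N} and \ref{L:inv}, this has norm at most
\[
C\big(\e^{2N}+\e^{-4}\e^{2N-4}\big)\e^{-3}\le C\e^{2N-11}\le\tfrac12.
\]
The image of $0$ has norm at most $C\e^{2N-1/2}$. So the map is a contraction of the ball, and its fixed point $w$ gives a zero $(\phi,\mu)=\mathcal Rw$ of $\mathcal N$. This proves the first bound in \eqref{small}. The second follows from $\|\tau_\mu\|_{C^3}\le C\e^{2N-7}$ and \eqref{newf}. The embedding $H^4\subset C^{2,1/2}$ yields \eqref{close}.

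By Observation \ref{Obs} we obtain a classical solution of \eqref{PB}. Since $\nabla\psi\ne0$ on the surface, it is smooth by the regularity theorem of Kinderlehrer and Nirenberg \cite{KN}. It converges exponentially to $\psi_\pm:=T(\psi^0_\pm)$. These limits are laminar solutions, because $\Pi(\psi^0_-)=0$ and $\tau_\mu(\psi^0_+)=0$, so that $\psi^0_\pm$ solve \eqref{ctrl}.
\end{proof}

The error in \eqref{close} decays more slowly than $h^0_x$. To see that $h$ is monotone we therefore need its behavior at infinity.

\begin{lem}\label{L:tail}
For the bore of Lemma \ref{L:sol} there are numbers $A_\pm$ and $\nu_\pm=\e(1+o(1))$ such that $r_\pm(x):=h(x)-d_\pm-A_\pm e^{-\nu_\pm|x|}$ satisfies
\[
|r_\pm(x)|+|r_\pm'(x)|\le C\e^{-2}e^{-3|X|/2}\qquad\text{for }\pm x\ge2.
\]
\end{lem}

\begin{proof}
See the Appendix.
\end{proof}

\begin{thm}[Existence of bores]\label{MT}
Let $g>0$, $0<d_-<d_+<2d_-$ and $Q\in(2gd_+,4gd_-)$. There is $m_0>0$ with the following property. Let $|m|\le m_0$, let $a$ be a profile as in \eqref{shape}, and let $n\in\mathbb N$. Then, for every sufficiently small $\e>0$, there are a vorticity function $f\in C_c^\infty(\R)$ and a $C^\infty$ solution $(h,\psi)$ of \eqref{PB} such that:
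\begin{itemize}
\item[$(i)$] the solution is a bore, and it converges exponentially as $x\to\pm\infty$ to laminar flows of depths $d_\pm$;
\item[$(ii)$] $h'>0$ on $\R$, and $\|h-a(\e\,\cdot)\|_{C^2(\R)}\le\e^n$;
\item[$(iii)$] on each vertical line $u-c$ has exactly one zero, which is simple and lies inside the fluid, and each limiting flow contains exactly one line of stagnation points.
\end{itemize}
\end{thm}

\begin{proof}
We choose $N\ge7$ with $2N-4>n$ and take the bore of Lemma \ref{L:sol}. It satisfies $(i)$ and the estimate in $(ii)$. In the variables $(x,y/h(x))$, the function $\psi_y$ converges to $\Psi_y$ as $\e\to0$, uniformly and together with its vertical derivative, by \eqref{small}. The same holds for the limiting flows. This gives $(iii)$.

It remains to show that $h'>0$. Let $X_1:=8\log(1/\e)$ and $x_1:=X_1/\e$. For $|X|\le X_1$ we have $h^0_x=\e G\ge\e^9/C$, while the error in \eqref{close} is $O(\e^{10})$. So $h'>0$ there. At $x=x_1$ we have $d_+-h\ge\e^8/C$ and $|r_+|\le C\e^{10}$. Hence $-A_+e^{-\nu_+x_1}\ge\e^8/C$. As $\e/2\le\nu_+\le3\e/2$, Lemma \ref{L:tail} shows for $X\ge X_1$ that
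\[
h'(x)\ge\big(\e^9/C-C\e^{10}\big)e^{-3(X-X_1)/2}>0.
\]
The argument for $X\le-X_1$ is the same.
\end{proof}

\begin{rem}
The restriction $d_+<2d_-$ is used only to make $\varrho_0$ positive. We do not know whether bores with a larger ratio of depths exist. The vorticity function in Theorem \ref{MT} is part of the construction, and it remains open whether two layers of constant vorticity, as in \cite{MM}, can form a bore.
\end{rem}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{L:app}]
We look for functions $w_j\in C^\infty(J)$ and $u_j\in C^\infty(J\times[0,1])$, $1\le j<N$, all vanishing at $a=d_\pm$, with $u_j=0$ at $z=0$ and $z=1$. Put
\[
w:=\sum_j\delta^jw_j,\qquad\tilde u:=\sum_j\delta^ju_j.
\]
We regard $w_j$ as a function of $s=s(a)$, and extend it smoothly to $[0,s_*]$ so that it vanishes on $[0,s_+/2]$. For small $\delta$, the function $\varrho_*+\sum_j\delta^j\mathcal Aw_j$ is admissible. Let $f_\delta$ be its vorticity function \eqref{frho}, multiplied by a fixed cutoff that equals $1$ near the range of $\Psi$.

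By \eqref{Abel}, the solution \eqref{param} with $s=s(a)$ now lives on an interval of length $a+w(a)$. We rescale it to $[0,1]$ and obtain a slow function $V$ with
\[
V_{zz}+(a+w)^2f_\delta(V)=0,\qquad V|_{z=0}=m,\qquad V|_{z=1}=0,\qquad V_z|_{z=1}=-(a+w)s.
\]
We set $U:=V+\tilde u$. On slow functions, the $x$-derivative at fixed $y$ acts as $\e\mathcal D$, where $\mathcal D:=G(a)(\partial_a-a^{-1}z\partial_z)$. Hence
\begin{align*}
R_1&=\Big(1-\Big(1+\frac wa\Big)^2\Big)f_\delta(V)+\frac{\tilde u_{zz}}{a^2}+f_\delta(V+\tilde u)-f_\delta(V)+\delta\,\mathcal D^2U,\\
R_2&=(1+\delta G^2)\Big(\Big(1+\frac wa\Big)s-\frac{\tilde u_z}a\Big)^2\Big|_{z=1}-s^2.
\end{align*}
Both residuals are slow. Whatever the choice of $w_j$ and $u_j$, they vanish for $\delta=0$ and for $a=d_\pm$.

We determine $(w_j,u_j)$ inductively. In the variable $y=az$, the coefficients of $\delta^j$ in $R_1$ and $R_2$ are
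\[
u_{j,yy}+f_0'(\Psi)u_j-\frac{2w_j}af_0(\Psi)+E_1\qquad\text{and}\qquad-2s\,u_{j,y}\big|_{y=a}+\frac{2w_j}as^2+E_2.
\]
The functions $E_1$ and $E_2$ are smooth, depend only on the terms of lower index, and vanish at $a=d_\pm$. With $\varphi:=u_j+w_jy\Psi_y/a$, the two coefficients vanish if and only if
\[
\varphi_{yy}+f_0'(\Psi)\varphi=-E_1,\qquad2s\,\varphi_y(a)=E_2.
\]
We add the condition $\varphi(0)=0$. The solutions of the homogeneous equation that vanish at $0$ are the multiples of $\Psi_a$, and $\Psi_{ay}(a,a)\ne0$ by \eqref{Psia}. So there is a unique solution $\varphi$. It is smooth in $a$ and vanishes for $a=d_\pm$. We define
\[
w_j:=-\varphi(a)/s,\qquad u_j:=\varphi-w_jy\Psi_y/a,
\]
so that $u_j$ vanishes at $y=0$ and $y=a$.

After $N-1$ steps the residuals vanish to order $N$ at $\delta=0$. They also vanish at the simple zeros $d_\pm$ of $G$, and are therefore $\delta^NG$ times slow functions.
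\end{proof}

\begin{proof}[Proof of Lemma \ref{L:tail}]
We treat $x\to+\infty$, the other end being identical, and write $d=d_+$ and $s=s_+$. On the strip $\R\times(0,d)$ we set
\[
\tilde\psi(x,y):=\psi(x,yh(x)/d),\qquad\varphi:=\tilde\psi-\psi_+-\frac yd(h-d)\psi_+'.
\]
Then $\varphi(x,0)=0$ and $\varphi(x,d)=s(h(x)-d)$. By Lemma \ref{L:sol}, the pair $(\tilde\psi-\psi_+,h-d)$ is $O(e^{-0.9X})$ in $C^{2,1/2}$ on cells of unit length in $x\ge0$. We expand the flattened equations about $(\psi_+,d)$ and use that $f$ is uniformly bounded in $C^3$. After multiplying $\varphi$ by a cutoff that vanishes for $x\le0$ and equals $1$ for $x\ge1$, we obtain
\begin{equation}\label{taileq}
\Delta\varphi+f'(\psi_+)\varphi=g_1,\qquad\big(\varphi_y-gs^{-2}\varphi\big)\big|_{y=d}=g_2.
\end{equation}
The data are supported in $x\ge0$, and they are $O(e^{-1.8X})$ in $C^{1/2}$ and $C^{1,1/2}$, respectively.

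By \eqref{small}, the Sturm--Liouville problem associated with \eqref{taileq} has the form $\mathfrak a+\e^2\mathfrak b+O(\e^3)$, evaluated at $a=d$. Lemmas \ref{L:SL} and \ref{L:diag} show that its first eigenvalue is $-\bar k^2\le-1/C$, its second is $\nu^2=\e^2(1+o(1))$, and the others exceed $1/C$. Let $\bar e_1$ and $\bar e_0$ be normalized eigenfunctions for $-\bar k^2$ and $\nu^2$, and write
\[
\varphi=c_1\bar e_1+c_0\bar e_0+\varphi_\perp.
\]
Then $-c_1''-\bar k^2c_1=\gamma_1$ and $-c_0''+\nu^2c_0=\gamma_0$, with $\gamma_j=O(e^{-1.8X})$. Since $c_j$ and $c_j'$ tend to $0$ as $x\to+\infty$, we have for $x\ge0$
\begin{align*}
c_1(x)&=\frac1{\bar k}\int_x^\infty\sin(\bar k(x-t))\gamma_1(t)\,dt=O(\e^{-1}e^{-1.8X}),\\
c_0(x)-Ae^{-\nu x}&=\frac1\nu\int_x^\infty\sinh(\nu(x-t))\gamma_0(t)\,dt=O(\e^{-2}e^{-1.8X}),
\end{align*}
with some constant $A$. The problem for $\varphi_\perp$ is coercive. We test it with $e^{3\e\min\{x,R\}}\varphi_\perp$ and let $R\to\infty$. This gives $\|e^{3X/2}\varphi_\perp\|_{H^1}\le C\e^{-1/2}$.

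Thus $\varphi-Ae^{-\nu x}\bar e_0$ is $O(\e^{-2}e^{-3X/2})$ in $L^2$ on cells of unit length in $x\ge0$. It also solves \eqref{taileq}, so local elliptic estimates give the same bound in $C^1$ for $x\ge2$. Restricting to $y=d$ completes the proof.
\end{proof}

\end{document}
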